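\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}

\title{Graph Matching at Every Constant Correlation\\ without a Model for the Edge Probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a quasipolynomial time algorithm for matching correlated random graphs whose edge probabilities are unknown and unstructured. Fix constants $\delta,\rho>0$. Let $P$ be \emph{any} matrix of edge probabilities whose entries are at most $n^{-\delta}$, and whose row sums are at least $n^{\delta}$ and within a factor $n^{o(1)}$ of each other. Given two $\rho$-correlated graphs drawn from $P$, one of them relabeled, our algorithm recovers the relabeling exactly in time $n^{O(\log n)}$, without being told $P$. It also tolerates correlation $1/\operatorname{polylog} n$, still in quasipolynomial time, and a polynomially small fraction of adversarial edits at every vertex.

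Earlier algorithms for every constant correlation were tied to particular models, chiefly the \ER{} model. For general edge probabilities, the best previous guarantee needed correlation $1-O(\log^{-2}n)$. Our proof rests on a structure theorem for bounded-length walks in arbitrary weighted graphs.
\end{abstract}

\section{Introduction}

In the \emph{graph matching problem} we receive two $n$-vertex graphs that are noisy copies of one network, with the vertex names of one copy scrambled, and we must restore the correspondence. A standard application is the de-anonymization of social networks~\cite{NS09}. In the worst case the problem is hard even when the graphs are nearly isomorphic, assuming Feige's random 3XOR hypothesis~\cite{OWWZ14}. Most of the theory therefore concerns random graphs.

\subsection{The correlated inhomogeneous model}

In the model of Pedarsani and Grossglauser~\cite{PG11}, the two graphs are independent subsamples of an \ER{} graph. Barak, Chou, Lei, Schramm and Sheng~\cite{BCL19} showed that, in two ranges of density, any constant correlation is enough for matching in time $n^{O(\log n)}$. They closed by asking for a method that is the same at all densities and does not depend on the \ER{} model. Ding and Li~\cite{DL23} later obtained polynomial time for \ER{} graphs of every polynomial average degree.

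Both results use the fact that all pairs of vertices have the same, known, edge probability. Real networks have communities, geometry and other structure, which we usually do not know. The following model, studied in~\cite{RS23,DFW25}, allows for this.

\begin{definition}\label{def:model}
Let $P=(p_{uv})$ be a symmetric $n\times n$ matrix of probabilities with zero diagonal. Independently for each pair $e$, let $G_0(e)$ and $\tilde G_1(e)$ be Bernoulli$(p_e)$ variables with correlation coefficient $\rho_e\ge\rho$. Let $G_1$ be $\tilde G_1$ relabeled by an unknown permutation $\pi^*$. We call $(G_0,G_1)$ a \emph{$\rho$-correlated pair from $P$}.

We say that $P$ is \emph{$(\delta,\beta,d)$-admissible} if $d\ge n^\delta$, all entries of $P$ are at most $n^{-\delta}$, and all row sums of $P$ lie in $[n^{-\beta}d,\,d]$.
\end{definition}

For example, draw a base graph with independent edges of probabilities $b_e\le1/2$, and subsample it twice at rate $\gamma$. This gives $p_e=\gamma b_e$ and $\rho_e\ge\gamma/2$.

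Admissibility restricts only the entries and the row sums. Subject to these bounds, $P$ may be a block model with any number of blocks, or a kernel on a latent space of any dimension. It may be a small multiple of the adjacency matrix of a worst-case regular graph. It need not expand, have low rank, or even be connected.

\begin{figure}[h]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Paper}&\textbf{Edge probabilities}&\textbf{Correlation}&\textbf{Time}\\\hline
Barak et al.~\cite{BCL19}&all equal, two ranges of degree&any constant&$n^{O(\log n)}$\\
Mao, Wu, Xu, Yu~\cite{MWXY23}&all equal&$\rho^2>\alpha$&polynomial\\
Ding, Li~\cite{DL23}&all equal, polynomial degree&any constant&polynomial\\
Chai, R\'acz~\cite{CR24}&two communities&$\rho^2>\alpha$&polynomial\\
Ding, Fei, Wang~\cite{DFW25}&inhomogeneous&$1-O(\log^{-2}n)$&polynomial\\
\textbf{This paper}&any admissible matrix&any constant&$n^{O(\log n)}$\\\hline
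\end{tabular}
\caption{Seedless matching algorithms. Here $\alpha\approx0.338$ is Otter's constant.}
\end{figure}

\subsection{Our results}

\begin{theorem}[Recovery]\label{thm:main}
For every $\delta\in(0,1)$ there are $\beta>0$, $C<\infty$ and a deterministic algorithm with the following property. Let $P$ be any $(\delta,\beta,d)$-admissible matrix, let $\rho\ge n^{-\beta}$, and let $(G_0,G_1)$ be a $\rho$-correlated pair from $P$. Given only $G_0,G_1,d$ and $\rho$, the algorithm runs in time
\[
n^{O(\rho^{-C}\log n)}
\]
and outputs $\pi^*$ with probability $1-o(1)$, uniformly in $P$.

This remains true if an adversary who sees everything first edits, in each graph, up to $n^{-\delta/2}d$ of the pairs at every vertex.
\end{theorem}

For constant $\rho$ the running time is $n^{O(\log n)}$, as in~\cite{BCL19}. Thus, among admissible matrices, no choice of communities or geometry makes matching more than quasipolynomially hard. On \ER{} graphs our algorithm is slower than that of~\cite{DL23}. Its advantage is that one algorithm handles every admissible $P$.

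The assumption of polynomial degree probably cannot be relaxed to polylogarithmic degree, even for constant $P$. In that regime, for $\rho^2<\alpha$, Ding, Du and Li~\cite{DDL23} prove a lower bound against polynomial tests of every degree $\exp(o(\sqrt{\log n}))$.

\paragraph{Hypothesis testing.} The algorithm only reports matches that it has verified, so it also detects correlation.

\begin{theorem}[Distinguishing]\label{thm:dist}
With the parameters of Theorem~\ref{thm:main}, the same algorithm distinguishes, with probability $1-o(1)$, a $\rho$-correlated pair from an admissible matrix from two independent graphs drawn from any two admissible matrices.
\end{theorem}

\subsection{Approach and techniques}

Suppose for this overview that $\rho$ is constant and all expected degrees equal $d$. If $P$ were known, we could form the centered matrix $W=(G-P)/\sqrt d$ for each graph $G$. Its entries have variances close to $K=P/d$, the transition matrix of a random walk.

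For \ER{} graphs this walk mixes in a bounded number of steps, and existing analyses depend on that. For general $P$ there are three difficulties. We cannot center. The walk may never mix. And different regions of the graph may behave differently, although we must match every one of them.

\subsubsection{Path sums as signatures}

Let $T(u,t)$ be the sum, over self-avoiding paths from $u$ to $t$ of a fixed length $\ell$, of the product of the entries of $W$ along the path. It has variance about $K^\ell(u,t)$, and its values in the two graphs have correlation about $\rho^\ell$.

Suppose that $U$ is a set in which every pair is joined by many such paths. The signs of $T$ on $U\times U$ then behave like a dense random matrix. If we guess the images of $O(\log n)$ seeds $t\in U$, the signs of $T(u,t)$ form a signature that identifies $u$. This guess is the only step that takes more than polynomial time.

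In place of centering, we clip the large eigenvalues of $G/\sqrt d$. Because the entries of $P$ are small, the result is within relative Frobenius distance $n^{-\delta/2}$ of $W$, whatever $P$ is.

\subsubsection{Test blocks}

We need suitable sets $U$ to exist for every $P$. The entropy of the walk is at most $\log n$, so at some bounded time, doubling the length of the walk adds at most $\eps\log n$ to it. From this we extract a \emph{test block}: a set $U$ with $K^\ell(u,t)\ge n^{-\zeta}/|U|$ for \emph{all} $u,t\in U$, where $\zeta$ is an arbitrarily small constant.

We also need an upper bound on $K^\ell$. Otherwise a few heavy paths could dominate $T(u,t)$ and bias its sign. We obtain one by working at the smallest scale at which a noticeable part of the graph is nearly closed under the walk, and ignoring the few vertices that are nearly closed at smaller scales. Test blocks appear only in the analysis. The algorithm never has to find them.

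\subsubsection{From a few vertices to all of them}

A correct guess matches a set that spans many common edges, while no false matching can do so. We can therefore verify a guess, remove the matched vertices, and start again.

The remaining set $Z$ depends on the input, so the analysis must hold for all $Z$ at once. Clipping makes the signatures stable under editing a small fraction of the edges. Concentration of measure then bounds the failure probability for a fixed $Z$ by $\exp(-|Z|n^{\delta/2})$, which is enough for a union bound. The same stability gives robustness to the adversary.

\subsection{Related work}

For sparse \ER{} graphs, constant correlation was reached in~\cite{MRT23}, and correlation above $\sqrt\alpha$ in~\cite{MWXY23,GMS24}; see~\cite{CWY26} for near-quadratic time. Information-theoretic conditions for inhomogeneous models appear in~\cite{RS23,Vas26}. Efficient algorithms for specific non-uniform models include~\cite{BFK14} for power-law graphs, \cite{CR24} for block models, and~\cite{HJLL26} for geometric graphs with correlated latent positions. The closest earlier result is~\cite{DFW25}. It runs in polynomial time and allows degrees as low as $\log^2n$, but it requires vanishing noise. Li~\cite{Li24} matches Gaussian matrices when a small principal minor is corrupted.

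Several of our ingredients have earlier sources. Guessing seeds and examining their distant neighborhoods is used in~\cite{MX20,DL23}. Sums over self-avoiding paths come from community detection~\cite{Mas14,HS17}, and we control them by color coding~\cite{AYZ95}. Verification by a core is from~\cite{CKMP19,RS23}, and growth by common neighbors is from~\cite{YG13,BCL19}. The lower bound on the low-degree weight of a sign follows~\cite{GL94}. The construction of test blocks is in the spirit of the entropic Balog--Szemer\'edi--Gowers lemma~\cite{Tao10} and of~\cite{ABS15}, and the upper bound on walks is a spectral profile argument~\cite{GMT06}.

\subsection{Organization}

Section~\ref{sec:verify} shows how to recognize true matches. Section~\ref{sec:recover} gives the algorithm and proves both theorems, using the existence of test blocks as a black box. Section~\ref{sec:blocks} constructs the blocks.

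\paragraph{Notation.} We identify graphs with adjacency matrices. For a matrix $M$ and a set $X$, we write $M[X]$ for the principal submatrix, padded with zeros when convenient, and $M(X)=\sum_{x,y\in X}M(x,y)$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. Constants $c,C>0$ depend only on $\delta$ and may change from line to line. We assume that $n$ is large.

In the analysis we relabel so that $\pi^*$ is the identity. A pair $(u,u')$ is \emph{true} if $u=u'$ and \emph{false} otherwise. We write $G_0,G_1$ for the graphs before the adversary's edits and $G_0',G_1'$ for the input. We put $Y_e=(G_0(e),G_1(e))$; these variables are independent.

\section{Distinguishing true and false matches}\label{sec:verify}

Let $\kappa=n^{-\delta/4}d$, so that $\kappa\ge n^{3\delta/4}$.

\begin{definition}
Let $f$ be a partial matching between the vertices of the two graphs. A \emph{witness} in $f$ for a pair $(u,u')$ is a pair $(v,v')\in f$ with $uv\in G_0'$ and $u'v'\in G_1'$. We call $f$ a \emph{core} if every pair of $f$ has at least $\kappa$ witnesses in $f$.
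\end{definition}

The largest core inside a partial matching is found by repeatedly deleting pairs with fewer than $\kappa$ witnesses. The adversary changes any number of witnesses by at most $2n^{-\delta/2}d\le\kappa/10$.

\begin{lemma}\label{lem:sound}
For a correlated pair, with probability $1-o(1)$ the following hold for all allowed edits.
\begin{enumerate}
\item If $f$ consists of true pairs, then no false pair has $\kappa$ witnesses in $f$.
\item Every core consists of true pairs.
\end{enumerate}
For two independent graphs, with probability $1-o(1)$ there is no nonempty core.
\end{lemma}

\begin{proof}
We use the Chernoff bound in the following form: a sum of independent indicators with mean at most $s/6$ is at least $s$ with probability at most $2^{-s}$.

For $u\ne u'$, the sum $\sum_xG_0(u,x)G_1(u',x)$ has independent terms and mean at most $n^{-\delta}d=o(\kappa)$. With high probability it is at most $\kappa/10$ for all $u\neq u'$. This gives the first claim.

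Next fix a partial matching $f$ that consists of $s$ false pairs. Count the pairs $e$ in its domain with $G_0(e)G_1(f(e))=1$. At most $s/2$ pairs have $f(e)=e$. Each remaining product depends on two of the variables $Y_e$, and each variable occurs in at most two products. So the products split into three classes, each consisting of independent indicators with total mean at most $n^{-\delta}ds$. The count therefore exceeds $\kappa s/10$ with probability at most $3\cdot2^{-\kappa s/40}$. There are at most $n^{2s}$ choices of $f$, so with high probability this happens for no $s$ and no $f$.

Now suppose that a core has $s\ge1$ false pairs. In the unedited graphs, each of them has at least $0.9\kappa$ witnesses, of which at most $0.1\kappa$ are true. The false pairs then span at least $0.4\kappa s$ common edges, a contradiction.

For independent graphs, all the products are independent for every partial matching $f$. The same count then applies to all $f$ and excludes every nonempty core.
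\end{proof}

\section{Recovering the ground truth permutation}\label{sec:recover}

\subsection{Test blocks for recovery}

The following deterministic statement is proved in Section~\ref{sec:blocks}.

\begin{theorem}[Test blocks]\label{thm:blocks}
For every $\eta\in(0,1/100]$ there are $\ell_*\in\mathbb N$ and $\zeta_*,\beta_*>0$ such that the following holds for large $n$. Let $K$ be a nonnegative symmetric matrix with zero diagonal, indexed by a set $Z$ of size $z\in[1,n]$. Suppose that its row sums are at most $1$ and that $K(Z)\ge n^{-\beta_*}z$.

Then there are a number $\zeta\in[\zeta_*,\eta/100]$, an integer $\ell\in[2/\eta,\ell_*]$, a number $N\in[1,n^{1+\eta}]$, a set $Z^*\subseteq Z$, and a family of sets $U_b\subseteq X_b\subseteq Z^*$, with the following properties. The sets $U_b$ are nonempty, pairwise disjoint, and of size at most $N$. Moreover, writing $K_*=K[Z^*]$ and $\varphi=n^{2\eta}/N$:
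\begin{enumerate}
\item \emph{Few vertices are ignored:} $|Z\setminus Z^*|\le n^{-100\zeta}z$.
\item \emph{Flatness:} $K_*^j(x,y)\le\varphi$ for all $x,y$ and all $j\ge\eta\ell$.
\item \emph{Connection:} $(K_*^\ell+K_*^{\ell+1})(u,t)\ge n^{-\zeta}/|U_b|$ for all $u\in X_b$ and $t\in U_b$.
\item \emph{Internal weight:} $K(X_b)\ge n^{-\zeta}|X_b|$.
\item \emph{Largeness:} $\sum_b|U_b|\ge n^{-\zeta}z$.
\end{enumerate}
\end{theorem}

We fix $\eta=\delta/100$, so that $\zeta\le\delta/10^4$. In Theorem~\ref{thm:main} we take
\[
\beta=\min\{\beta_*/3,\ \zeta_*/(2\ell_*+2)\}.
\]
We apply Theorem~\ref{thm:blocks} to submatrices of the variance matrix $K$ defined by
\[
W_i=\frac{G_i-P}{\sqrt d},\qquad K(u,v)=\E\,W_i(u,v)^2=\frac{p_{uv}(1-p_{uv})}{d}.
\]
Put $\omega=n^{-\delta}$. Then $P/(2d)\le K\le P/d$ entrywise, and $K$ has row sums at most $1$. Also,
\begin{equation}\label{eq:small}
W_i(u,v)^2\le\omega,\qquad K^j(u,v)\le\omega\quad(j\ge1),\qquad \big\|P[Z]/\sqrt d\big\|_F^2\le\omega|Z|.
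\end{equation}

Call a nonempty set $Z$ \emph{heavy} if $K(Z)\ge n^{-\beta_*}|Z|$. For each heavy $Z$ we fix one choice of the objects in Theorem~\ref{thm:blocks}. This choice depends only on $P$ and $Z$.

Let $F=G_0\cap G_1$. Its mean satisfies $\rho P\le\E F\le P$ entrywise. Put $L=\log n$. The matrix Bernstein inequality~\cite{Tro12} states that a sum of independent centered symmetric $n\times n$ matrices, each of norm at most $R$ and with $\|\sum\E M^2\|\le v$, has norm at least $s$ with probability at most $2n\exp(-s^2/(2v+2Rs/3))$. Hence, with probability at least $1-e^{-c\log^2n}$,
\begin{equation}\label{eq:norms}
\|W_0\|\le L,\qquad\|W_1\|\le L,\qquad\|F-\E F\|\le L\sqrt d.
\end{equation}

\subsection{The recovery algorithm}

For a symmetric matrix $M$, let $\clip(M)$ be obtained by moving each eigenvalue to the nearest point of $[-L,L]$. This is the Frobenius projection onto the convex set $\{\|M\|\le L\}$, so it is $1$-Lipschitz in Frobenius norm. Define
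\[
S_j(M)(u,t)=\sum_{\substack{u=x_0,\,x_1,\dots,\,x_j=t\\\text{all distinct}}}\ \prod_{a=1}^jM(x_{a-1},x_a),\qquad T_\ell(M)=S_\ell(M)+S_{\ell+1}(M).
\]
Color the vertices independently and uniformly from $\{0,\dots,j\}$, and let $D_a$ be the diagonal indicator matrix of color $a$. Then
\begin{equation}\label{eq:color}
S_j(M)=(j+1)^{j+1}\,\E_{\text{colors}}\big[D_0MD_1M\cdots MD_j\big].
\end{equation}
Telescoping the product shows that, for $\ell\le\ell_*$ and $\|M\|,\|M'\|\le L$,
\begin{equation}\label{eq:lip}
\|T_\ell(M)-T_\ell(M')\|_F\le CL^{\ell_*}\|M-M'\|_F .
\end{equation}

Let $\theta=c_*\rho^{\ell_*+1}$, where $c_*>0$ is the constant in Proposition~\ref{prop:ideal} below. Our choice of $\beta$ gives $\theta\ge n^{-\zeta_*}$. Let $m=\lceil6\theta^{-2}\log n\rceil$.

\begin{algorithm}[Recovery]\label{alg:main}
Start with the empty matching $g$, and repeat the following round until $g$ is perfect.
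\begin{enumerate}
\item Let $Z_0,Z_1$ be the unmatched vertices of the two graphs, and let $A_i=\clip(G_i'[Z_i]/\sqrt d)$.
\item Try every \emph{guess}, consisting of a length $\ell\le\ell_*$, a power of two $\tau\in[1/n,1]$, and seeds $(t_1,t_1'),\dots,(t_m,t_m')\in Z_0\times Z_1$, with repetitions allowed. For each guess:
\begin{enumerate}
\item Give each $(u,u')\in Z_0\times Z_1$ the score
\[
\frac1m\sum_{a=1}^m\tanh\frac{T_\ell(A_0)(u,t_a)}{\tau}\ \tanh\frac{T_\ell(A_1)(u',t_a')}{\tau}.
\]
\item Take any maximal matching among the pairs of score at least $2\theta$, and compute the largest core inside it.
\end{enumerate}
\item If some guess gave a nonempty core, add one such core to $g$. Otherwise stop and report failure.
\item While some pair of unmatched vertices has at least $\kappa$ witnesses in $g$, add it to $g$.
\end{enumerate}
\end{algorithm}

There are at most $n$ rounds, and each takes time $n^{2m+O(1)}$. This is the running time in Theorem~\ref{thm:main}. All thresholds in the analysis have inverse polynomial slack, so we ignore numerical precision.

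By Lemma~\ref{lem:sound}, with high probability $g$ only ever contains true pairs, and so $Z_0=Z_1$. It remains to show that step~3 never fails.

\subsection{Moments of path sums}

Fix a heavy set $Z$ and its test blocks. For each $b$, let $\tau_b$ be a power of two with
\[
\tfrac14n^{-2\zeta}\le\tau_b^2|U_b|\le n^{-2\zeta}.
\]
Then $\tau_b\in[1/n,1]$ and $\varphi/\tau_b^2\le n^{3\eta}$. For symmetric matrices $M_0,M_1$ indexed by $Z$, define the \emph{block score}
\[
s_b(u,u';M_0,M_1)=\frac1{|U_b|}\sum_{t\in U_b}\tanh\frac{T_\ell(M_0)(u,t)}{\tau_b}\ \tanh\frac{T_\ell(M_1)(u',t)}{\tau_b}.
\]
We first compute its mean for the ideal input, which is exactly centered and supported on $Z^*$:
\[
\bar s_b(u,u')=\E\,s_b\big(u,u';W_0[Z^*],W_1[Z^*]\big).
\]

\begin{lemma}\label{lem:moments}
Let $W\in\{W_0,W_1\}$ and $j\in\{\ell-1,\ell,\ell+1\}$. For every $Y\subseteq Z^*$ and all $x,t$,
\[
\E\,S_j(W[Y])(x,t)^4\le C\big(K_*^j(x,t)^2+\omega\varphi^2\big).
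\]
For distinct $x,t\in Z^*$,
\[
K_*^j(x,t)-C\omega\varphi\ \le\ \E\,S_j(W[Z^*])(x,t)^2\ \le\ K_*^j(x,t).
\]
\end{lemma}

\begin{proof}
Distinct paths from $x$ to $t$ have distinct edge sets. So the second moment is the total $K_*$-weight of the self-avoiding paths, which is at most $K_*^j(x,t)$. The walks with $x_a=x_{a'}$, for given $a<a'$, have total weight at most
\[
\max_yK_*^{a'-a}(y,y)\cdot K_*^{j-(a'-a)}(x,t).
\]
Both exponents are positive because $x\ne t$, and one of them is at least $\eta\ell$. By flatness and \eqref{eq:small}, this product is at most $\omega\varphi$. Summing over $a,a'$ gives the lower bound.

For the fourth moment, by \eqref{eq:color} and Minkowski's inequality it suffices to treat the $(x,t)$ entry of $D_0W[Y]D_1\cdots W[Y]D_j$ for one fixed coloring. Its fourth power is a sum over quadruples of paths that visit the colors in order. A quadruple has nonzero mean only if each of its edges is used at least twice. So at each step, either all four paths use one edge, or they use two edges twice each.

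Cut the quadruple at every position where all four paths are at the same vertex. A segment of length one, from $y$ to $y'$, contributes $\E W(y,y')^4\le\omega K_*(y,y')$. Inside a segment of length $a\ge2$, the paths occupy exactly two vertices at each interior position. They therefore form the same two pairs throughout the segment, and such segments contribute at most $3K_*^a(y,y')^2$ in total. In both cases the contribution is at most $3\omega K_*^a(y,y')$, a kernel with row and column sums at most $3\omega$.

There are at most $2^j$ sequences of segment lengths, and we bound each of them.
\begin{itemize}
\item A single segment contributes at most $3K_*^j(x,t)^2$.
\item Suppose there are several segments and one has length at least $\eta\ell$. Its kernel is at most $3\varphi^2$ entrywise. Summing out the other segments gives at most $9\omega\varphi^2$.
\item Otherwise there are at least $1/(2\eta)=50/\delta$ segments. The total is at most $(3\omega)^{50/\delta}$, which is at most $\omega\varphi^2$ because $\varphi\ge1/n$.\qedhere
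\end{itemize}
\end{proof}

\begin{proposition}\label{prop:ideal}
There is $c_*>0$, depending only on $\delta$, such that for every $b$:
\begin{enumerate}
\item $\bar s_b(u,u)\ge4c_*\rho^{\ell_*+1}=4\theta$ for all $u\in X_b$;
\item $|\bar s_b(u,u')|\le n^{-\delta/4}$ for all distinct $u,u'\in Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\tau=\tau_b$, $T_i=T_\ell(W_i[Z^*])$ and $H_i=\tanh(T_i/\tau)$, applied entrywise. The diagonal of $H_i$ vanishes, as do its rows outside $Z^*$.

\emph{True pairs.} Let $u\in X_b$ and $t\in U_b\setminus\{u\}$, and put $\sigma^2=(K_*^\ell+K_*^{\ell+1})(u,t)$. The connection property gives $\sigma^2\ge n^{-3\eta}\varphi$ and $\tau\le n^{-\zeta/2}\sigma$. Let $\xi=T_0(u,t)$. The path sums of lengths $\ell$ and $\ell+1$ are orthogonal, so Lemma~\ref{lem:moments} gives
\[
\sigma^2/2\le\E\xi^2\le\sigma^2,\qquad\E\xi^4\le C\sigma^4 .
\]
By H\"older's inequality, $\E|\xi|\ge(\E\xi^2)^{3/2}/(\E\xi^4)^{1/2}\ge c\sigma$. Since $x\tanh(x/\tau)\ge|x|-\tau$ for all real $x$, we obtain $\E[\xi H_0(u,t)]\ge c\sigma$.

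Expand $H_0(u,t)$ in the orthonormal basis $\prod_{e\in S}W_0(e)/\sqrt{K(e)}$, where $S$ ranges over sets of pairs with $p_e>0$. Call the coefficients $\hat h(S)$. The polynomial $\xi$ has degree at most $\ell+1$ and norm at most $\sigma$, so Cauchy--Schwarz gives $\sum_{|S|\le\ell+1}\hat h(S)^2\ge c$. The entry $H_1(u,t)$ is the same function of $G_1$. Hence
\[
\E\,H_0(u,t)H_1(u,t)=\sum_S\hat h(S)^2\prod_{e\in S}\rho_e\ \ge\ c\rho^{\ell+1}.
\]
The connection property and \eqref{eq:small} force $|U_b|\ge2$, so at least half of the $t\in U_b$ differ from $u$. Averaging over $t$ proves the first claim.

\emph{False pairs.} Let $u\ne u'$ and $t\in U_b$. We may assume that $u,u'\in Z^*$ and $t\ne u$. Let $\tilde T_1$ and $\tilde H_1$ be defined like $T_1$ and $H_1$, but with the vertex $u$ deleted. Then $(T_1-\tilde T_1)(u',t)$ is the sum over the paths that pass through $u$. Its second moment is at most
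\[
\sum_{j\in\{\ell,\ell+1\}}\ \sum_{a=1}^{j-1}K_*^a(u',u)K_*^{j-a}(u,t)\le C\omega\varphi .
\]
Thus $\E|H_1(u',t)-\tilde H_1(u',t)|\le C\sqrt{\omega\varphi}/\tau\le C\sqrt\omega\,n^{2\eta}$.

Condition on all $Y_e$ with $u\notin e$. This fixes $\tilde H_1(u',t)$. It also fixes the coefficients in
\[
T_0(u,t)=\sum_{x\in Z^*}W_0(u,x)R(x),\qquad R(x)=(S_{\ell-1}+S_\ell)\big(W_0[Z^*\setminus\{u\}]\big)(x,t).
\]
Replace the independent variables $W_0(u,x)$, one at a time, by centered Gaussians of the same variance. Once all are replaced, the mean of $\tanh(T_0(u,t)/\tau)$ is zero, because $\tanh$ is odd. The third derivative of $\tanh$ is bounded. Both $W_0(u,x)$ and its replacement have third absolute moment at most $C\sqrt\omega K(u,x)$. By Taylor's theorem, the conditional mean of $H_0(u,t)$ is therefore at most
\[
C\tau^{-3}\sqrt\omega\sum_xK(u,x)|R(x)|^3
\]
in absolute value. Lemma~\ref{lem:moments} and flatness give $\E|R(x)|^3\le C\varphi^{3/2}$, so this expression has mean at most $C\sqrt\omega\,n^{5\eta}$. Altogether,
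\[
|\E\,H_0(u,t)H_1(u',t)|\le Cn^{-\delta/2+5\eta}\le n^{-\delta/4}.\qedhere
\]
\end{proof}

\subsection{The scores concentrate on every vertex set}

For a heavy set $Z$ of size $z$, a \emph{trial} is a set $f$ of at most $z$ triples $(b,u,u')$ such that, for each $b$, the pairs $(u,u')$ form a partial matching of $Z$ to itself. Put
\[
\Psi_f(M_0,M_1)=\sum_{(b,u,u')\in f}s_b(u,u';M_0,M_1),\qquad\bar\Psi_f=\sum_{(b,u,u')\in f}\bar s_b(u,u').
\]

\begin{lemma}\label{lem:uniform}
With probability $1-o(1)$, for all allowed edits, every heavy set $Z$ and every trial $f$ for $Z$,
\[
\Big|\Psi_f\big(\clip(G_0'[Z]/\sqrt d),\,\clip(G_1'[Z]/\sqrt d)\big)-\bar\Psi_f\Big|\le n^{-40\zeta}z .
\]
\end{lemma}

\begin{proof}
Fix $Z$ and $f$.

\emph{Stability.} Let $M_0,M_1,M_0',M_1'$ have norm at most $L$, and let $\Delta=T_\ell(M_0)-T_\ell(M_0')$. Replacing $M_0$ by $M_0'$ changes the term of $(b,u,u')$ by at most
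\[
\frac1{\tau_b|U_b|}\sum_{t\in U_b}|\Delta(u,t)|\le2n^{\zeta}\Big(\sum_{t\in U_b}\Delta(u,t)^2\Big)^{1/2}.
\]
Each $(b,u)$ occurs at most once in $f$, and the sets $U_b$ are disjoint. By Cauchy--Schwarz, the total change is at most $2n^\zeta\sqrt z\,\|\Delta\|_F$. The same argument applies to $M_1$, so \eqref{eq:lip} gives
\begin{equation}\label{eq:stable}
|\Psi_f(M_0,M_1)-\Psi_f(M_0',M_1')|\le n^{\zeta+o(1)}\sqrt z\sum_{i=0,1}\|M_i-M_i'\|_F .
\end{equation}

Let $\Phi$ be the value of $\Psi_f$ on the clipped, unedited graphs, and let $r=n^{-100\zeta}dz$. Changing at most $r$ of the variables $Y_e$ changes each $G_i[Z]/\sqrt d$ by at most $\sqrt{2r/d}$ in Frobenius norm. By \eqref{eq:stable}, it changes $\Phi$ by at most $n^{-48\zeta}z$. The adversary touches at most $n^{-\delta/2}dz\le r$ pairs inside $Z$, so this bound also covers the edits.

\emph{The mean.} On the event \eqref{eq:norms}, clipping fixes $W_i[Z]$, and $\|W_i[Z^*]\|\le L$. Hence
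\[
\big\|\clip(G_i[Z]/\sqrt d)-W_i[Z^*]\big\|_F\le\big\|P[Z]/\sqrt d\big\|_F+\big\|W_i[Z]-W_i[Z^*]\big\|_F .
\]
The first term on the right is at most $\sqrt{\omega z}$. The square of the second has mean at most $2|Z\setminus Z^*|\le2n^{-100\zeta}z$. Since $|\Psi_f|\le z$ always, the complement of \eqref{eq:norms} contributes negligibly. Thus \eqref{eq:stable} gives $|\E\Phi-\bar\Psi_f|\le n^{-48\zeta}z$.

\emph{Concentration.} Let $h$ be a function of $(Y_e)_{e\subseteq Z}$ that changes by at most $1$ when one variable changes. Its Doob martingale has increments bounded by $1$. The increment at $e$ has conditional variance at most $\Pr[Y_e\ne(0,0)]\le2p_e$, and these bounds sum to at most $dz$. Freedman's inequality~\cite{Fre75} gives
\[
\Pr\big[|h-\E h|\ge s\big]\le2\exp\Big(-\frac{s^2}{2dz+2s/3}\Big).
\]
Take $h$ to be the Hamming distance to the set of inputs on which $\Phi$ is at most its median. Since $\Pr[h=0]\ge1/2$, we have $\E h\le C\sqrt{dz}\le r/2$. Therefore
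\[
\Pr[h\ge r]\le2\exp(-cn^{-200\zeta}dz)\le\exp(-zn^{\delta/2}).
\]
The same holds for the set on which $\Phi$ is at least its median. So $\Phi$ is within $n^{-48\zeta}z$ of its median, except with probability $2\exp(-zn^{\delta/2})$. In particular, its median and mean differ by at most $2n^{-48\zeta}z$.

Adding these errors proves the stated bound for the fixed pair $(Z,f)$. There are at most $n^z(n^3+1)^z$ such pairs with $|Z|=z$. A union bound over them and over $z$ finishes the proof.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
With probability $1-o(1)$, the bounds \eqref{eq:norms} and the conclusions of Lemmas~\ref{lem:sound} and~\ref{lem:uniform} hold. By the Chernoff bound, we may also assume that every vertex has degree at least $\rho n^{-\beta}d/2\ge n^{-2\beta}d/2$ in $F$. The matching $g$ then contains only true pairs. Consider a round that starts with a nonempty unmatched set $Z$, of size $z$.

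\emph{The set $Z$ is heavy.} For $v\in Z$, the pair $(v,v)$ has fewer than $\kappa$ witnesses in $g$. So $v$ has at most $1.1\kappa$ neighbors in $F$ outside $Z$, and $F(Z)\ge n^{-2\beta}dz/3$. By \eqref{eq:norms},
\[
P(Z)\ge(\E F)(Z)\ge F(Z)-L\sqrt d\,z\ge n^{-2\beta}dz/4 .
\]
Hence $K(Z)\ge n^{-2\beta}z/8\ge n^{-\beta_*}z$.

\emph{Each block has a good guess.} Abbreviate $s_b(u,u')=s_b(u,u';A_0,A_1)$. Choose $m$ seeds $t_a=t_a'$ independently and uniformly from $U_b$, and use the parameters $\ell$ and $\tau_b$. By Hoeffding's inequality, the score of a given pair differs from $s_b(u,u')$ by more than $\theta$ with probability at most $2n^{-3}$. So some choice of seeds makes all these differences at most $\theta$. Let $f_b$ be the maximal matching that the algorithm computes for that guess.

\emph{These guesses make few mistakes.} Let $r_0=\lceil n^{-20\zeta}z\rceil\le z$, and recall that $\theta\ge n^{-\zeta}$.

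Every pair of $f_b$ has $s_b\ge\theta$. Suppose that the matchings $f_b$ together contain $r_0$ false pairs. These form a trial, so Lemma~\ref{lem:uniform} and Proposition~\ref{prop:ideal} give
\[
\theta r_0\le n^{-\delta/4}r_0+n^{-40\zeta}z\le(n^{-\delta/4}+n^{-20\zeta})r_0,
\]
which is impossible.

Similarly, suppose that there are $r_0$ choices of $b$ and $u\in X_b$ for which $(u,u)$ has score below $2\theta$ under the guess for $b$. Each has $s_b(u,u)<3\theta$. They form a trial, so $3\theta r_0\ge4\theta r_0-n^{-40\zeta}z$, which is again impossible.

A true pair of score at least $2\theta$ is missing from the maximal matching $f_b$ only if it meets a false pair of $f_b$. Each false pair meets at most two true pairs. Therefore the sets $X_b'=\{u\in X_b:(u,u)\in f_b\}$ satisfy
\[
\sum_b|X_b\setminus X_b'|\le3n^{-20\zeta}z .
\]

\emph{Some guess gives a core.} By largeness, there is a block with
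\[
|X_b\setminus X_b'|\le3n^{-19\zeta}|U_b|\le3n^{-19\zeta}|X_b|.
\]
Deleting a vertex lowers $K(\cdot)$ by at most $2$. So $X_b'$ is nonempty, and the internal weight property gives $K(X_b')\ge n^{-\zeta}|X_b'|/2$. By \eqref{eq:norms},
\[
F(X_b')\ge\rho d\,K(X_b')-L\sqrt d\,|X_b'|\ge4\kappa|X_b'| .
\]
Hence $F[X_b']$ has a nonempty subgraph of minimum degree at least $2\kappa$. Its vertices form a core inside $f_b$, even after the edits.

So step~3 succeeds in every round, and the algorithm ends with $g=\pi^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Report correlation if Algorithm~\ref{alg:main} returns a perfect matching. For a correlated pair it does so with high probability. For independent graphs, Lemma~\ref{lem:sound} shows that with high probability it fails in the first round.
\end{proof}

\section{Test blocks}\label{sec:blocks}

We now prove Theorem~\ref{thm:blocks}. In this section all matrices are nonnegative and symmetric, are indexed by at most $n$ vertices, and have row sums at most $1$. In particular they have operator norm at most $1$.

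A nonempty set $Y$ is \emph{$a$-dense} if each of its vertices has total weight at least $a$ to $Y$. If $Y$ has no $a$-dense subset, we can order its vertices so that each has weight less than $a$ to the later ones. In that case $K(Y)\le2a|Y|$.

\subsection{Finding one block}

\begin{lemma}\label{lem:oneblock}
For every $\zeta\in(0,1)$ and $j_0\in\mathbb N$ there are $\ell_0\in\mathbb N$ and $\beta'>0$ such that the following holds for large $n$. If $Y$ is $n^{-\beta'}$-dense for $K$, then there are an integer $\ell\in[j_0,\ell_0]$, a nonempty set $U\subseteq Y$, and a set $X\supseteq U$ such that
\[
(K^\ell+K^{\ell+1})(u,t)\ge\frac{n^{-\zeta}}{|U|}\quad\text{for all }u\in X,\ t\in U,\qquad\text{and}\qquad K(X)\ge n^{-\zeta}|X| .
\]
\end{lemma}

\begin{proof}
Put $\eps=\zeta/300$, $\ell_0=4j_02^{\lceil1/\eps\rceil}$ and $\beta'=\zeta/(30\ell_0)$. Let $Q$ be obtained from $K[Y]$ by normalizing each row to have sum $1$. This is a reversible Markov kernel, and $K\ge n^{-\beta'}Q$ entrywise on $Y$.

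Run the chain from its reversible stationary distribution. Let $h_k\in[0,\log n]$ be the conditional entropy of its position at time $k$, given its starting point. Among the values $k=2^ij_0$ with $0\le i<\lceil1/\eps\rceil$, there is one with
\[
h_{2k}-h_k\le\eps\log n .
\]

Draw $s$ from the stationary distribution, and then draw $t$ and $u$ independently from $Q^k(s,\cdot)$. By reversibility, $(t,s,u)$ is distributed as the chain at times $0,k,2k$. So the ratio $R=Q^k(s,u)/Q^{2k}(t,u)$ satisfies $\E\log R=h_{2k}-h_k$. Summing over $u$ for fixed $s,t$ shows that $\E[1/R]\le1$. The negative part of $\log R$ thus has mean at most $1$, and the positive part has mean at most $2\eps\log n$. By Markov's inequality,
\[
\Pr[R>n^{40\eps}]\le1/20 .
\]

Given $s$, write $\mu=Q^k(s,\cdot)$. Call $t$ and $u$ \emph{linked} if
\[
Q^{2k}(t,u)\ge n^{-40\eps}\mu(u)\qquad\text{and}\qquad Q^{2k}(u,t)\ge n^{-40\eps}\mu(t).
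\]
By symmetry in $t$ and $u$, we can fix $s$ so that two independent samples from $\mu$ are linked with probability at least $0.9$. Let $U_0$ be the set of vertices linked to a set of $\mu$-measure at least $2/3$. Then $\mu(U_0)\ge0.7$. Any $u,v\in U_0$ are both linked to a common set of measure at least $1/3$. Summing over midpoints in that set gives
\[
Q^{4k}(u,v)\ge\tfrac13n^{-80\eps}\mu(v).
\]

List $U_0$ in decreasing order of $\mu$. The harmonic sum up to $n$ is at most $1+\log n$, so for some $i$ the $i$th value is at least $1/(2i\log n)$. Let $U$ consist of the first $i$ vertices. Put $\ell=4k$ and $a=n^{-\zeta/3}$. For all $u,v\in U$,
\begin{equation}\label{eq:block}
K^\ell(u,v)\ge\frac{n^{-\beta'\ell-80\eps}}{6|U|\log n}\ge\frac a{|U|}.
\end{equation}

It remains to construct $X$. Let $y=K\one_U$. Its entries lie in $[0,1]$ and sum to at most $|U|$. Since $\ell$ is even and $\|K\|\le1$, \eqref{eq:block} gives
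\[
\|y\|^2\ge\|K^{\ell/2}\one_U\|^2\ge a|U|.
\]
Let $U^+=\{v:y(v)\ge a/2\}$ and $X=U\cup U^+$. The vertices outside $U^+$ contribute at most $a|U|/2$ to $\|y\|^2$. Hence $\sum_{v\in U^+}y(v)$ is at least $a|U|/2$, and it is also at least $a|U^+|/2$. It follows that $K(X)\ge a|X|/4\ge n^{-\zeta}|X|$. Finally, for $v\in U^+$ and $t\in U$, \eqref{eq:block} gives
\[
K^{\ell+1}(v,t)\ge\frac{y(v)\,a}{|U|}\ge\frac{a^2}{2|U|}\ge\frac{n^{-\zeta}}{|U|}.\qedhere
\]
\end{proof}

\subsection{Walks spread when small sets are sparse}

\begin{lemma}\label{lem:flat}
Fix $\beta_0>0$, let $n$ be large, and let $1\le N_0\le n$. Suppose that $K$ has zero diagonal and has no $n^{-\beta_0}$-dense set of size at most $N_0$. Then $K^j(x,y)\le49/N_0$ for all $x,y$ and all $j\ge2\lceil2/\beta_0\rceil$.
\end{lemma}

\begin{proof}
Let $|Y|\le N_0$. Using the ordering described at the start of this section, write $K[Y]=O+O^\top$, where $O$ is nonnegative with row sums at most $n^{-\beta_0}$ and column sums at most $1$. Then $\|O\|\le n^{-\beta_0/2}$, and so $\|K[Y]\|\le2n^{-\beta_0/2}$.

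Let $v$ be a nonnegative vector with $\|v\|_1\le1$. Then $\|Kv\|_1\le1$ as well. Let $Y$ be the set of coordinates at which $v$ or $Kv$ exceeds $2/N_0$, so that $|Y|\le N_0$. Outside $Y$, each of the two vectors has Euclidean norm at most $\sqrt{2/N_0}$. Therefore
\[
\|Kv\|\le2n^{-\beta_0/2}\|v\|+2\sqrt{2/N_0}.
\]
Iterate this $i=\lceil2/\beta_0\rceil$ times, starting from a coordinate vector $e_x$. We get
\[
\|K^ie_x\|\le2^i/n+4\sqrt{2/N_0}\le7/\sqrt{N_0}.
\]
By Cauchy--Schwarz, $K^{2i}(x,y)\le49/N_0$. Further multiplication by $K$ cannot increase the largest entry.
\end{proof}

\subsection{Choosing the scale}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
Let $r=\lceil1/\eta\rceil$ and $\beta_0=\eta$. For $i=1,\dots,r$, put
\[
\zeta_i=\beta_{i-1}/100,\qquad j_i=2\lceil2/\beta_{i-1}\rceil .
\]
Let $\ell_i$ and $\beta_i'$ be given by Lemma~\ref{lem:oneblock} for the parameters $\zeta_i$ and $\lceil j_i/\eta\rceil$. Put $\beta_i=\min\{\beta_i'/2,\ \zeta_i/3\}$. Finally, set $\ell_*=\max_i\ell_i$, $\zeta_*=\zeta_r$ and $\beta_*=\beta_r/2$.

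Say that level $i$ is \emph{covered} if $Z$ contains disjoint $n^{-\beta_i}$-dense sets, each of size at most $n^{i\eta}$, with total size at least $n^{-\beta_i}z$.

Level $0$ is not covered, because the diagonal of $K$ is zero. Level $r$ is covered. To see this, repeatedly delete from $Z$ a vertex whose weight to the remaining set is below $n^{-\beta_r}$. What remains has total weight at least $(n^{-\beta_*}-2n^{-\beta_r})z\ge n^{-\beta_r}z$. So it is an $n^{-\beta_r}$-dense set of at least that size.

Hence there is an $i\ge1$ such that level $i-1$ is not covered and level $i$ is covered. Put $\zeta=\zeta_i$ and $N=n^{i\eta}$.

\emph{The set $Z^*$.} Take a maximal family of disjoint $n^{-\beta_{i-1}}$-dense sets of size at most $n^{(i-1)\eta}$. Let $Z^*$ be the complement of their union in $Z$. Since level $i-1$ is not covered,
\[
|Z\setminus Z^*|<n^{-\beta_{i-1}}z=n^{-100\zeta}z .
\]
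By maximality, Lemma~\ref{lem:flat} applies to $K_*$ with $N_0=n^{(i-1)\eta}$. It gives $K_*^j(x,y)\le49n^\eta/N\le\varphi$ for all $j\ge j_i$.

\emph{The blocks.} Let $Y_1,Y_2,\dots$ be sets that cover level $i$, with total size $y\ge n^{-\beta_i}z$. Then $\sum_aK(Y_a)\ge n^{-\beta_i}y$.

From each $Y_a$, first delete the vertices outside $Z^*$. Then, as long as the remainder contains an $(n^{-\beta_i}/4)$-dense set, apply Lemma~\ref{lem:oneblock} to that set and the matrix $K_*$. This is allowed because $n^{-\beta_i}/4\ge n^{-\beta_i'}$. Record the resulting triple $(\ell,U,X)$, and delete $U$ from the remainder.

The recorded sets $U$ are disjoint and have size at most $N$. Each recorded triple has the connection and internal weight properties. Each also has $\eta\ell\ge j_i\geq2$, which gives flatness.

When the process stops, the remainders have total weight at most $n^{-\beta_i}y/2$. Each deleted vertex lowered the total weight by at most $2$. So the recorded sets $U$ have total size at least
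\[
n^{-\beta_i}y/4-n^{-100\zeta}z\ge n^{-2\beta_i}z/5 .
\]
Keep only the triples with the value of $\ell$ that accounts for the most vertices. Their sets $U$ have total size at least $n^{-2\beta_i}z/(5\ell_*)\ge n^{-\zeta}z$. This is largeness.
\end{proof}

\section*{Discussion and open problems}

We have shown that matching at any constant correlation needs no model for the edge probabilities, provided that they are polynomially small and the expected degrees are polynomially large and nearly equal. Three limitations remain.

First, the running time is quasipolynomial, and its constants grow like a tower in $1/\delta$. The exponent $\log n$ comes only from the number of seeds. For \ER{} graphs, Ding and Li~\cite{DL23} amplify the information in a constant number of seeds, and it is natural to ask whether this can be done inside test blocks.

Second, we need the entries of $P$ to be small, since this is what lets clipping replace centering. We do not know how to handle a base graph that keeps each edge of an arbitrary host with constant probability.

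Third, the expected degrees may differ only by a factor $n^\beta$. The obstacle is a set of edges that all join low-degree vertices to much larger hubs, for which a different centering argument seems necessary.

\end{document}
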